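# Inelastic encounters in continuous stellar dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study encounters of well separated galaxies in the three dimensional gravitational Vlasov–Poisson system. At leading order their centers obey the $N$-body problem, in which hyperbolic scattering is elastic. We prove that the kinetic solution is never elastic. If stable isotropic galaxies arrive from infinity, pass each other at a large distance and keep their stars, then they leave with strictly larger internal energy and strictly smaller orbital energy. No symmetry and no rate of convergence are assumed. The proof combines an adiabatic limit, a reduction to nearly radial stellar orbits, and Hofer's energy–capacity inequality.

**Mathematics subject classification.** Primary: 35Q83. Secondary: 35B40, 37J11, 70F10, 85A05.

## 1. Introduction and statement of the main results

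A collisionless stellar system is described by a distribution function $f(t,x,v)\ge0$ on $\mathbb R\times\mathbb R^3\times\mathbb R^3$ which solves
$$
\partial_tf+v\cdot\nabla_xf-\nabla\phi_f\cdot\nabla_vf=0,\qquad \phi_f=-\frac1{4\pi|\cdot|}*\rho_f,\qquad \rho_f=\int f\,dv. \tag{1}
$$
Our solutions are bounded and compactly supported, locally uniformly in time. The field is then log-Lipschitz, $f$ is transported by a measure preserving flow, and the energy
$$
H(f)=\frac12\iint|v|^2f\,dx\,dv-\frac12\int|\nabla\phi_f|^2dx
$$
is conserved.

By a *galaxy* we mean a nonzero, compactly supported steady state
$$
Q=F\big(\tfrac12|v|^2+\phi_Q(|x|)\big),
$$
where $F$ is continuous, vanishes on $[e_0,\infty)$ for some $e_0<0$, and is real analytic with $F'<0$ on $(-\infty,e_0)$. This class contains all compactly supported isotropic polytropes with decreasing profile, and all King models.

Galaxies which are far apart move approximately like point masses. Campos, del Pino and Dolbeault [3] turned this approximation into exact solutions of (1) for relative equilibria of the $N$-body problem. In their solutions each component feels a tide which is constant in the rotating frame, and survives unchanged forever. We ask whether galaxies can also survive a tide which varies. The basic test is scattering: can $N$ galaxies come from infinity, deflect each other, and leave in their original states, as point masses do?

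We say that $f=\sum_{j=1}^Nf_j$, defined for all $t\in\mathbb R$, is an *$N$-galaxy solution of size $R$* if each $f_j\ge0$ is transported by the flow of $f$, and if
$$
g_j(t,y,w):=f_j\big(t,x_j(t)+y,v_j(t)+w\big)
$$
is supported in $\{|y|\le R,\ |w|\le R\}$ for all $t$. Here $x_j$ is the center of mass of $f_j$ and $v_j=\dot x_j$. Given galaxies $Q_j$ with masses $m_j$, the solution is *incoming* if $g_j(t)\to Q_j$ in $L^1$ as $t\to-\infty$, for every $j$. It is *elastic* if the same also holds as $t\to+\infty$. When the limits exist, we write
$$
v_j^\pm=\lim_{t\to\pm\infty}v_j(t),\qquad \Delta E_j=\lim_{t\to+\infty}H(g_j(t))-H(Q_j).
$$

**Theorem 1.** *Let $Q_1,Q_2$ be galaxies and let $R,\eta>0$. There are $L_0$ and $C$ with the following property. Let $f$ be an incoming two-galaxy solution of size $R$. Assume that at $t=0$ the vectors $x_1-x_2$ and $v_1-v_2$ are orthogonal, as they are at closest approach, and that*
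$$
L:=|x_1-x_2|\ge L_0,\qquad |v_1-v_2|^2\ge(1+\eta)\,\frac{m_1+m_2}{2\pi L}.
$$
*Then $v_j^\pm$ and $\Delta E_j$ exist, $0<\Delta E_j\le CL^{-6}$ for $j=1,2$, and*
$$
\frac12\sum_jm_j|v_j^+|^2=\frac12\sum_jm_j|v_j^-|^2-\sum_j\Delta E_j. \tag{2}
$$
*In particular $f$ is not elastic.*

The condition on the velocity says only that it exceeds the escape velocity by a fixed factor. There is no upper bound on the speed, and no exceptional set of masses, profiles or impact parameters.

For $N$ bodies, let $G\ge0$ and consider
$$
X_j''=G\sum_{k\ne j}\frac{m_k}{4\pi}\frac{X_k-X_j}{|X_k-X_j|^3}. \tag{3}
$$
The case $G=0$ describes encounters with small deflection. A solution is *hyperbolic* if $|X_j(\tau)-X_k(\tau)|\ge c\langle\tau\rangle$ on $\mathbb R$ for all $j\neq k$ and some $c>0$, where $\langle\tau\rangle=1+|\tau|$. The *tidal matrix* of body $j$ is
$$
M_j(\tau)=\sum_{k\ne j}\frac{m_k}{4\pi}\,\frac{|X_{jk}|^2\,\mathrm I-3X_{jk}\otimes X_{jk}}{|X_{jk}|^5},\qquad X_{jk}=X_j-X_k .
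$$

**Theorem 2.** *Let $Q_1,\dots,Q_N$ be galaxies, $X$ a hyperbolic solution of (3), and $R>0$. There are $\delta>0$ and $C$ with the following property. Let $f$ be an incoming $N$-galaxy solution of size $R$ such that, for some $L>0$ and $0<\nu\le\delta$,*
$$
\Big|\frac1{L^3\nu^2}-G\Big|+\sum_j\Big|\frac{x_j(0)}L-X_j(0)\Big|+\sum_j\Big|\frac{v_j(0)}{L\nu}-X_j'(0)\Big|\le\delta .
$$
*Then $v_j^\pm$ and $\Delta E_j$ exist, (2) holds, and $0\le\Delta E_j\le CL^{-6}$. Moreover, $\Delta E_j>0$ for every $j$ such that $M_j\not\equiv0$.*

If the bodies lie in a plane at some time, then every $M_j$ is positive in the normal direction at that time. So all galaxies are heated in planar motions, and whenever $N\le3$. For $N=4$, $M_j(\tau)=0$ forces the three edges at $X_j$ to be mutually orthogonal. This cannot happen at two vertices, so these encounters are inelastic too.

The theorems have limits. They give no explicit lower bound on $\Delta E_j$, and they do not cover parabolic or close encounters. They also do not assert that an incoming solution keeps size $R$ forever. They say that it must either exceed that size or lose orbital energy.

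In Section 2 we pass to the frame of one galaxy, explain the mechanism and discuss earlier work. Section 3 concerns an isolated galaxy, and Section 4 its linear response to a static tide. Section 5 shows that this response governs the nonlinear problem. In Section 6 we prove that elasticity imposes an exact constraint on the angular momenta of the stars. Section 7 shows that the constraint is violated. The Appendix states the known results that we use.

## 2. The setup

We argue along sequences and omit the index. Consider a hyperbolic solution $X$ of (3), a sequence of incoming $N$-galaxy solutions of size $R$, and numbers $L,\nu>0$ such that
$$
\varepsilon:=L^{-3}\to0,\qquad \frac\varepsilon{\nu^2}\to G,\qquad \frac{x_j(0)}L\to X_j(0),\qquad \frac{v_j(0)}{L\nu}\to X_j'(0). \tag{4}
$$
We do not yet assume that $\nu\to0$. Note that $\varepsilon^{2/3}/\nu\to0$. Throughout, $\tau=\nu t$. Constants $C$ are uniform along the sequence, while $C_f$ may depend on the solution. We enlarge $R$ so that it exceeds the radii of the galaxies.

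Fix $j$ and write $g,Q,m,M$ for $g_j,Q_j,m_j,M_j$. The velocities $X_k'$ are bounded, so $|M|\le C\langle\tau\rangle^{-3}$ and $|M'|\le C\langle\tau\rangle^{-4}$. For a traceless symmetric matrix $A$, put $\chi_A(y)=\frac12\,y\cdot Ay$.

**Lemma 1.** *Far enough along the sequence, $|x_k-x_l|\ge cL\langle\tau\rangle/2$ for $k\ne l$, and the limits $v_k^\pm$ exist. In $B_R$, the function $g$ solves the Vlasov equation with potential $\phi_g+\Psi(t,y)+d(t)\cdot y$. Here $\Psi$ is harmonic in $y$, $\Psi(t,0)=0$, and, uniformly in $t$,*
$$
\|\Psi-\varepsilon\chi_{M(\tau)}\|_{C^2(B_R)}+|d|=o(\varepsilon)\langle\tau\rangle^{-3},\qquad
\|\partial_t\Psi-\varepsilon\nu\chi_{M'(\tau)}\|_{L^\infty(B_R)}=o(\varepsilon\nu)\langle\tau\rangle^{-4}.
$$

*Proof.* Let $\xi_k(\tau)=x_k(t)/L$. A component exerts no net force on itself. Hence, as long as $|\xi_k-\xi_l|\ge c\langle\tau\rangle/2$, the $\xi_k$ solve (3) with coupling $\varepsilon/\nu^2$ and an error $O(L^{-1}\langle\tau\rangle^{-3})$. Thus $\xi\to X$ in $C^1([-\tau_1,\tau_1])$ for each $\tau_1$.

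For $|\tau|\ge\tau_1$, both accelerations are $O(\tau^{-2})$, so
$$
|\xi'-X'|+\langle\tau\rangle^{-1}|\xi-X|\le o(1)+C/\tau_1 .
$$
For large $\tau_1$ this keeps the bodies separated for all time. Since $\tau_1$ is arbitrary, the left side tends to zero uniformly. The accelerations are integrable, so the $v_k^\pm$ exist.

The other components create the potential
$$
\phi^{\rm ext}(t,y)=-\sum_{k\neq j}\int\frac{\rho_{g_k}(t,y')\,dy'}{4\pi|x_j-x_k+y-y'|}.
$$
Let $\Psi$ be $\phi^{\rm ext}$ minus its Taylor polynomial of degree one at $y=0$, and let $d=\nabla\phi^{\rm ext}(t,0)+\dot v_j$. Taylor expansion gives the estimate of $\Psi$, and of the part of $\partial_t\Psi$ in which $x_j-x_k$ is differentiated.

In the remaining part, $\partial_t\rho_{g_k}=-\operatorname{div}\int wg_k\,dw$ and $\iint wg_k=0$. That part is therefore $O(L^{-5}\langle\tau\rangle^{-5})$, and $L^{-5}=o(\varepsilon\nu)$.

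Finally, $g$ has zero momentum, so $md=-\int\rho_g\nabla\Psi$. Since $\int y\rho_g=0$, the term $\chi_M$ does not contribute to this integral. $\square$

The mechanism is as follows. When $\nu$ is small, adiabatic invariance protects most stars, and the heating is invisible at the order of the tidal deformation. But a star with angular momentum of order $\nu$ moves back and forth along a needle, whose axis precesses at a rate of order $\nu$. Such stars resonate with the tide, and receive a net torque which depends on the direction of the axis.

In an elastic encounter, on the other hand, the incoming and outgoing energies of every star are equal. Formally, the outgoing angular momentum then Poisson-commutes with the incoming energy. So it is constant on each incoming invariant torus and cannot depend on the direction of the axis. These asymptotic quantities are only known to be continuous, and symplectic rigidity is what justifies the commutation.

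The stability of one galaxy was proved by Guo and Rein [6] for energy minimizers, and by Lemou, Méhats and Raphaël [10] for decreasing isotropic profiles. We rely on the latter work. For the gravitational Hartree equation, solutions which decouple into solitons in one time direction were constructed by Krieger, Martel and Raphaël [9] and by Wu [17]. Whether decoupling can occur in both time directions is a separate problem. Martel and Merle proved inelasticity for the quartic KdV equation [12] and for the energy critical wave equation in dimension five [13], using refined approximate solutions. We are not aware of an earlier inelasticity theorem for (1).

In astrophysics, tidal heating is computed by formal perturbation theory [1, 15]. Weinberg [16] stressed that resonances defeat adiabatic protection, and the picture of an orbit as a slowly turning figure goes back to Lynden-Bell [11]. The idea that the energy–capacity inequality controls uniform limits of Hamiltonians comes from $C^0$ symplectic topology [5, 8, 14]. The one-sided maximal function argument in Lemma 8 is borrowed from transport theory [2, 4].

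## 3. The isolated galaxy

### 3.1. Some notations

For $z=(y,w)$, let
$$
e=\tfrac12|w|^2+\phi_Q(y),\qquad \Lambda=y\wedge w,\qquad D=w\cdot\nabla_y-\nabla\phi_Q\cdot\nabla_w .
$$
Let $\Phi^t$ be the flow of $D$. Put $e_*=\phi_Q(0)$ and $\mathcal U=\{e<e_0\}$. The function
$$
\varrho(s)=\int F(\tfrac12|w|^2+s)\,dw=4\pi\sqrt2\int_s^\infty F(e)\sqrt{e-s}\,de
$$
is $C^1$, and it is analytic for $s<e_0$. Hence $\int|F'(e)|\,dw=|\varrho'(\phi_Q)|$ is bounded, and $\Phi^t$ is analytic in $\mathcal U$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of
$$
\mathcal H=L^2(\mathcal U,|F'(e)|\,dz).
$$

Except for radial and circular orbits, the level sets of $J=(e,\Lambda)$ in $\mathcal U$ are two dimensional tori. Near each of them there are smooth coordinates $(J,\theta)\in\mathbb R^4\times\mathbb T^2$ in which $\Phi^t$ translates $\theta$ at a velocity depending on $J$. If $T$ is the radial period, then
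$$
dz=2\pi T\,de\,\frac{d\Lambda}{|\Lambda|}\times(\text{normalized measure on the torus}). \tag{5}
$$
A torus is *nonresonant* if the orbits of $\Phi^t$ are dense in it.

### 3.2. Coercivity of the energy

Let $\mathcal K$ be the set of functions $g$ which are equimeasurable with $Q$, supported in $\{|y|,|w|\le R\}$, and satisfy $\int yg\,dz=0$. An incoming solution has $g(t)\in\mathcal K$ for all $t$. Put
$$
\delta\rho=\rho_g-\rho_Q,\qquad h=\phi_g-\phi_Q,\qquad B(g)=\int e\,(g-Q)\,dz .
$$
Then
$$
E(g):=H(g)-H(Q)=B(g)-\tfrac12\|\nabla h\|_{L^2}^2. \tag{6}
$$

**Lemma 2.** *(i) There is $\delta_1>0$ such that, for $g\in\mathcal K$ with $\|g-Q\|_{L^1}\le\delta_1$,*
$$
\|g-Q\|_{L^1}^2+\|\delta\rho\|_{L^2}^2\le CB(g)\le C'E(g).
$$
*(ii) If $a$ is bounded and continuous, then as $\lambda\to0_+$, uniformly in $g\in\mathcal K$,*
$$
-\frac1\lambda\int a\,(g-Q)\,dz\le\frac{B(g)}{\lambda^2}+\frac12\|a\|^2+o(1).
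$$

*Proof.* Let $P(s)=\int_s^\infty F$ and $P^*(r)=\sup_s(-rs-P(s))$. For any bounded function $a$,
$$
P^*(g)\ge-g(e+a)-P(e+a),\qquad P^*(Q)=-Qe-P(e).
$$
Equimeasurability gives $\int P^*(g)=\int P^*(Q)$. Therefore
$$
B(g)\ge-\int a\,(g-Q)\,dz-\int\!\!\int_0^{a(z)}\big(F(e)-F(e+s)\big)\,ds\,dz. \tag{7}
$$
The inner integral lies between $0$ and $|a|\,(F(e-|a|)-F(e+|a|))$.

Since $\varrho\in C^1$, the last term of (7) is at most $C\|a\|_{L^\infty}^2$ when $|a|\le1$. It is at most $C\|a\|_{L^2(dy)}^2$ if in addition $a$ depends only on $y$. The functions in $\mathcal K$ and their densities are uniformly bounded. So we may take
$$
a=-c\|g-Q\|_{L^1}\operatorname{sign}(g-Q)\qquad\text{and}\qquad a=-c\,\delta\rho
$$
with $c$ small. This gives the first inequality of (i).

To prove (ii), replace $a$ by $\lambda a$ in (7) and divide by $\lambda^2$. The inner integral then converges almost everywhere to $\frac12|F'|a^2$. It is dominated by $C\lambda^{-1}(F(e-C\lambda)-F(e+C\lambda))$. This majorant converges almost everywhere, and its integral converges to that of its limit because $\varrho\in C^1$. Generalized dominated convergence gives (ii).

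If $\delta_1$ is small, Theorem A(a) provides $y_0$ such that
$$
\|\nabla\phi_g-\nabla\phi_Q(\cdot-y_0)\|_{L^2}^2\le CE(g).
$$
Both $E(g)$ and $\|\nabla h\|_{L^2}$ are small, so $|y_0|\le1$. Test $\rho_Q(\cdot-y_0)-\rho_g$ against a smooth compactly supported function equal to $y$ on $B_{R+1}$. This gives $m|y_0|\le CE(g)^{1/2}$. Hence $\|\nabla h\|_{L^2}^2\le CE(g)$, and (6) completes the proof. $\square$

### 3.3. Nearly radial orbits

Let $I\subset(e_*,e_0)$ be a compact interval, and let $\mathcal N=\{e\in I,\ |\Lambda|\le\lambda_I\}$ with $\lambda_I>0$ small. Write $\mathcal R_\beta=\exp(\beta\wedge\cdot)$ for the rotation with vector $\beta$, acting on both $y$ and $w$. Let $T(e)$ be the time that the radial orbit of energy $e$ takes to go from one end to the other.

**Lemma 3.** *(i) On $\mathcal N$ there are smooth first integrals $T$ and $\beta$, with $\beta$ parallel to $\Lambda$, such that*
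$$
\Phi^{T}z=-\mathcal R_\beta z,\qquad \beta=\big(T(e)\,b(e)+o(1)\big)\Lambda\quad\text{as }\Lambda\to0 .
$$
*The function $b$ is continuous, positive and bounded on $(e_*,e_0)$.*

*(ii) $|\nabla_z\Phi^t|\le C\langle t\rangle$ on $\mathcal N$.*

*(iii) Almost every point of $\mathcal U$ lies on a nonresonant torus.*

*Proof.* The apocenters form a smooth section $\Sigma\subset\{y\cdot w=0\}$ of $\mathcal N$. It is transverse to the flow, also at $\Lambda=0$. The return time $T$ is therefore smooth.

The return point of $z\in\Sigma$ is close to $-z$ and has the same values of $e$, $\Lambda$ and $|y|$. So it equals $-\mathcal R_\beta z$ for a small vector $\beta$ parallel to $\Lambda$. This vector is smooth, because
$$
\frac{\sin|\beta|}{|\beta|}\,\beta=-\frac{y\wedge y(T)}{|y|^2}.
$$
The flow commutes with rotations and with $z\mapsto-z$, so $T$ and $\beta$ extend as first integrals. For every integer $i$,
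$$
\Phi^tz=\Phi^{t-iT}\big((-1)^i\mathcal R_{i\beta}z\big).
$$
Differentiating with $i$ fixed and close to $t/T$ proves (ii).

To compute $b$, let $x(t)$ be the signed position on the radial orbit, with $x(0)=r_+$ and $x(T)=-r_+$. The transverse variation $\xi$ with $\xi(0)=0$ and unit angular momentum satisfies $(\xi/x)'=x^{-2}$. Since $x$ is odd about $T/2$,
$$
Tb=\frac{\xi(T)}{x(T)}=\operatorname{f.p.}\int_0^T\frac{dt}{x^2}=\operatorname{f.p.}\int_{-r_+}^{r_+}\frac{dx}{x^2\sqrt{2(e-\phi_Q)}},
$$
where f.p. is the Hadamard finite part. For the harmonic potential $\tilde\phi=e_*+(e-e_*)x^2/r_+^2$, the last integrand has the same singular part at $0$, and its finite part vanishes. Thus
$$
Tb=\sqrt2\int_0^{r_+}\Big(\frac1{\sqrt{e-\phi_Q}}-\frac1{\sqrt{e-\tilde\phi}}\Big)\frac{dx}{x^2}.
$$
The derivative of $\phi_Q$ with respect to $r^2$ is one sixth of the mean density in $B_r$. Inside the galaxy, this is a positive, strictly decreasing, $C^1$ function of $r^2$. Consequently, for $0<x<r_+$,
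$$
0<\phi_Q-\tilde\phi\le Cx^2(r_+^2-x^2),\qquad C^{-1}\le\frac{e-\phi_Q}{r_+^2-x^2}\le C .
$$
It follows that $0<Tb\le C$ and $T\ge C^{-1}$, uniformly in $e$. This proves (i).

For fixed $e$, the angle swept in one radial period is analytic in $|\Lambda|$, and it is not constant because $b>0$. It is therefore commensurable with $\pi$ for only countably many values of $|\Lambda|$. Now (iii) follows from (5). $\square$

## 4. A linear theory

Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto functions of $(e,\Lambda)$, that is, the average over tori. If $\langle k,Da\rangle=0$ for all $a\in C_c^\infty(\mathcal U)$, then $k$ is invariant under $\Phi^t$. Lemma 3(iii) then gives $k=\Pi k$.

For $k\in\mathcal H$, let $h_k$ be the potential of the distribution $-|F'|k$. Then $\int\nabla h_k\cdot\nabla h_{k'}=\langle h_k,k'\rangle$. Define
$$
\mathcal H_0=\{k\in\mathcal H:\ \Pi k=0,\ \langle k,y\rangle=0\},\qquad q(k,k')=\langle k-h_k,k'\rangle .
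$$

**Lemma 4.** *For each traceless symmetric matrix $A$ there is a unique $k_A\in\mathcal H_0$ such that*
$$
q(k_A,k)=\langle\chi_A,k\rangle\qquad\text{for all }k\in\mathcal H_0. \tag{8}
$$
*It is the unique minimizer of $\frac12q(k,k)-\langle\chi_A,k\rangle$ on $\mathcal H_0$. The total potential $\psi_A=\chi_A+h_{k_A}$ is Lipschitz on $B_R$, and*
$$
k_A=(1-\Pi)\psi_A,\qquad \psi_A(y)=u(|y|)\,\hat y\cdot A\hat y,\qquad \hat y=y/|y|,
$$
*where $u$ is independent of $A$ and $u(0)=0$.*

*Let $\gamma(e)$ be the time average of $u(|y|)$ on the radial orbit of energy $e$. Then $\gamma$ is continuous on $(e_*,e_0)$ and takes arbitrarily small nonzero values.*

*Proof.* Let $\Pi_e$ be the projection onto functions of $e$ alone. For $k\in\mathcal H_0$ we have $\Pi_ek=0$. By Theorem A(b),
$$
q(k,k)=\|k\|^2-2\langle k,h_k-\Pi_eh_k\rangle+\|\nabla h_k\|_{L^2}^2\ge\|\nabla h_k\|_{L^2}^2-\|h_k-\Pi_eh_k\|^2\ge0 .
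$$
If $q(k,k)=0$, then $h_k=y_0\cdot\nabla\phi_Q$ for some $y_0$. The condition $\langle k,y\rangle=0$ forces $y_0=0$, and then $k=0$. The map $k\mapsto\nabla h_k$ is compact from $\mathcal H$ to $L^2$, so $q$ is coercive on $\mathcal H_0$. This gives existence, uniqueness and minimality.

By uniqueness, $k_A$ is even in $z$, and $A\mapsto\psi_A$ commutes with rotations. For fixed $y$, the linear form $A\mapsto\psi_A(y)$ is thus invariant under rotations about $y$. It is therefore a multiple of $\hat y\cdot A\hat y$, and it vanishes if $y=0$.

By (8), $k_A$ is the projection of $\psi_A$ onto $\mathcal H_0$. By parity this projection is $(1-\Pi)\psi_A$. Since $\psi_A\in H^2_{\rm loc}$ is continuous, $k_A$ is bounded. Hence so are its density and $\nabla h_{k_A}$.

Suppose that $\gamma\equiv0$. We have
$$
T(e)\gamma(e)=\sqrt2\int_0^{r_+}\frac{u(r)\,dr}{\sqrt{e-\phi_Q(r)}},
$$
so the injectivity of Abel's transform gives $u=0$ inside the galaxy. Then $k_A=0$ and $\psi_A=\chi_A$, which is absurd for $A\neq0$. Thus $\gamma\not\equiv0$. Since $\gamma$ is continuous and $\gamma(e)\to u(0)=0$ as $e\to e_*$, the last claim follows. $\square$

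## 5. The nonlinear response

**Lemma 5.** *Far enough along the sequence, $\Delta E=\lim_{t\to+\infty}E(g(t))$ exists and $0\le\Delta E\le C\varepsilon^2$. If $\Delta E=0$, then $\psi:=h+\Psi+d\cdot y$ satisfies, for all $t\in\mathbb R$,*
$$
\begin{gathered}
B(g)^{1/2}+\|g-Q\|_{L^1}+\|\delta\rho\|_{L^2}+\|\psi\|_{W^{1,4}(B_R)}\le C\varepsilon\langle\tau\rangle^{-3},\\
\|\nabla\psi\|_{L^\infty(B_R)}\le C\varepsilon^{2/3}\langle\tau\rangle^{-2}.
\end{gathered}\tag{9}
$$

*Proof.* The uniform force $-d$ does no work, since $g$ has zero momentum. By the mean value property, $\int\Psi\rho_Q=0$ at all times. Hence
$$
W:=E(g)+\int\Psi\,\delta\rho\,dy\qquad\text{satisfies}\qquad \dot W=\int\partial_t\Psi\,\delta\rho\,dy,\quad W(-\infty)=0. \tag{10}
$$
On a half-line $(-\infty,t]$ where $\|g-Q\|_{L^1}\le\delta_1$, Lemmas 1 and 2 give $\sup E\le C\varepsilon(\sup E)^{1/2}$. Thus $E\le C\varepsilon^2$ and $\|g-Q\|_{L^1}\le C\varepsilon$ there. By continuity these bounds hold on $\mathbb R$. Since $\dot W$ is integrable, $\Delta E$ exists.

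For $t\le0$, the same argument on $(-\infty,t]$ gives $\sup E\le C\varepsilon\langle\tau\rangle^{-3}(\sup E)^{1/2}$. If $\Delta E=0$, it also applies on $[t,\infty)$ for $t\ge0$. This proves the first line of (9). The second line follows from
$$
\|\nabla h\|_{L^\infty}\le C\|\delta\rho\|_{L^2}^{2/3}\|\delta\rho\|_{L^\infty}^{1/3}. \tag{11}
$$
$\square$

**In the rest of this section and in Section 6 we assume that $\Delta E=0$ along the sequence.**

Let $a\in C_c^\infty(\mathcal U)$. Integration by parts gives $-\int Q\,\nabla\psi\cdot\nabla_wa=\langle\psi,Da\rangle$. The Vlasov equation and (9) therefore yield
$$
\nu\frac d{d\tau}\int(g-Q)\,a\,dz=\int(g-Q)\,Da\,dz+\langle\psi,Da\rangle+O\big(\varepsilon^{5/3}\langle\tau\rangle^{-5}\big), \tag{12}
$$
where the constant in the remainder depends on $a$.

**Lemma 6.** *Let $\zeta$ be either a Dirac mass or a continuous function with $|\zeta|\le C\langle\tau\rangle$. Put $A=\int\zeta M\,d\tau$. Along a subsequence, there is $k\in\mathcal H_0$ such that*
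$$
\frac1\varepsilon\int\zeta\,(g-Q)\,d\tau\rightharpoonup-|F'|k\ \text{ as measures},\qquad \frac1\varepsilon\int\zeta\,\psi\,d\tau\to h_k+\chi_A\ \text{ in }W^{1,4}(B_R).
$$
*If $\zeta\equiv1$, or if $\zeta\in C_c^\infty$ and $\nu\to0$, then $k=k_A$.*

*Proof.* By (9), a limit measure $\mu$ exists along a subsequence. Apply Lemma 2(ii) to $\pm a$ with $\lambda=\varepsilon\langle\tau\rangle^{-3}$. This gives $|\int a\,d\mu|\le C(1+\|a\|^2)$, hence $|\int a\,d\mu|\le C\|a\|$ by homogeneity. So $\mu=-|F'|k$ with $k\in\mathcal H$. The densities are bounded in $L^2$, which gives the strong convergence of the potentials.

The centering of $g$ gives $\langle k,y\rangle=0$. If $a\in C_c^\infty(\mathcal U)$ depends only on $(e,\Lambda)$, then $Da=0$. Integrating (12) from $-\infty$ gives
$$
\int(g-Q)\,a\,dz=O(\varepsilon^{5/3}/\nu)=o(\varepsilon).
$$
By (9) and dominated convergence, $\langle k,a\rangle=0$. Hence $\Pi k=0$.

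In the last two cases, multiply (12) by $\zeta/\varepsilon$ and integrate. The left side tends to zero, so $\langle h_k+\chi_A-k,Da\rangle=0$ for all $a$. Thus $h_k+\chi_A-k$ lies in the range of $\Pi$, which implies (8). $\square$

Time averages are not enough, because fast oscillations of $\psi$ could act on the stars. The energy identity excludes them.

**Proposition 1.** *If $\nu\to0$, then $r:=\psi-\varepsilon\psi_{M(\tau)}$ satisfies*
$$
\int_{\mathbb R}\langle\tau\rangle\,\|\nabla r\|_{L^4(B_R)}\,d\tau=o(\varepsilon).
$$

*Proof.* By Lemma 6 and (9), $\delta\rho/\varepsilon$ converges weakly in $L^2(d\tau\,dy)$ to the density of $-|F'|k_{M(\tau)}$. Using (10) and then (8), we get for each $\tau$
$$
\frac W{\varepsilon^2}\to-\int_{-\infty}^\tau\langle\chi_{M'},k_M\rangle\,d\tau'=-\frac12\,q(k_{M(\tau)},k_{M(\tau)}).
$$
The right side is the minimum in Lemma 4 for $A=M(\tau)$.

Now let $k\in\mathcal H_0$ be any limit given by Lemma 6 for the Dirac mass at $\tau$. Lemma 2(ii) with $\lambda=\varepsilon$ gives $\frac12\|k\|^2\le\liminf B(g)/\varepsilon^2$. Moreover $\nabla h/\varepsilon\to\nabla h_k$ in $L^2(\mathbb R^3)$. By (6),
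$$
\tfrac12q(k,k)-\langle\chi_{M(\tau)},k\rangle\le\lim W/\varepsilon^2 .
$$
So $k=k_{M(\tau)}$. Hence $r/\varepsilon\to0$ in $W^{1,4}(B_R)$ for each $\tau$. We conclude by (9) and dominated convergence. $\square$

## 6. The symplectic constraint

In this section we fix one solution, far enough along the sequence. Let $Z_t=(Y_t,\dot Y_t)$ be the flow of the potential $\phi_Q+\psi$ from time $0$ to time $t$. Fix $e_1\in(e_0,\phi_Q(R))$ and put $\mathcal V=\{e<e_1\}$.

By (9), $e$ and $\Lambda$ vary by at most $C\varepsilon^{2/3}/\nu=o(1)$ along any trajectory which meets $\mathcal V$. Such a trajectory stays in a fixed compact subset of $\{|y|<R\}$. The limits
$$
K_\pm=\lim_{t\to\pm\infty}e\circ Z_t,\qquad \Lambda_\pm=\lim_{t\to\pm\infty}\Lambda\circ Z_t
$$
are uniform on $\mathcal V$, hence continuous.

**Lemma 7.** *We have $F(K_+)=F(K_-)$ on $\mathcal V$, and*
$$
\|\nabla\psi(t)\|_{L^\infty(B_R)}\le C_f\langle t\rangle^{-7/3},\qquad \|\nabla^2h(t)\|_{L^{7/2}(\mathbb R^3)}\le C_f\langle t\rangle^{-15/7}.
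$$

*Proof.* Since $g(t)\circ Z_t=g(0)$ and $g(t)\to Q$ in $L^1$ at both ends, $g(0)=F(K_\pm)$ almost everywhere on $\mathcal V$. The first claim follows by continuity. Also $Z_t(\mathcal V)\supset\operatorname{supp}Q$, so $\mathcal V$ carries all the mass of $g(0)$.

By (9), $|e\circ Z_t-K_\pm|\le s(t):=C_f\langle t\rangle^{-1}$ for $\pm t\ge0$. Therefore
$$
F(e+s(t))\le g(t)\le F(e-s(t)).
$$
Since $\varrho\in C^1$, this gives $\|\delta\rho\|_{L^\infty}\le C_f\langle t\rangle^{-1}$. The first estimate follows from (11). The second follows from the Calderón–Zygmund inequality and $\|\delta\rho\|_{L^{7/2}}\le\|\delta\rho\|_{L^2}^{4/7}\|\delta\rho\|_{L^\infty}^{3/7}$. $\square$

Both exponents exceed $2$, which is what the next lemma needs. Take $\mathcal N$ as in Section 3.3 and an open interval $I_1$ whose closure lies in the interior of $I$. Put
$$
\mathcal N_1=\{e\in I_1,\ |\Lambda|<\lambda_I/2\},\qquad \mathcal O=\{z\in\mathcal V:\ K_-\in I_1,\ |\Lambda_-|<\lambda_I/2\}.
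$$
Trajectories starting in $\mathcal O$ remain in $\mathcal N$.

**Lemma 8.** *The limit $\Omega=\lim_{t\to-\infty}\Phi^{-t}\circ Z_t$ exists uniformly on $\mathcal O$. It is a continuous, proper, measure preserving map from $\mathcal O$ to $\mathcal N_1$. It satisfies $(e,\Lambda)\circ\Omega=(K_-,\Lambda_-)$ and*
$$
|Z_t(z)-\Phi^t\Omega(z)|\le C\int_{-\infty}^t\langle t-t'\rangle\,|\nabla\psi(t',Y_{t'}(z))|\,dt'. \tag{13}
$$
*Almost every $z\in\mathcal O$ is the only preimage of $\Omega(z)$.*

*Proof.* We have
$$
\frac d{dt'}\Phi^{t-t'}(Z_{t'})=\nabla_z\Phi^{t-t'}(Z_{t'})\,\big(0,-\nabla\psi(t',Y_{t'})\big).
$$
Lemmas 3(ii) and 7 give the convergence and (13). The map is proper because $K_-$ and $\Lambda_-$ are continuous and $|K_--e|$ is small. For $a\in C_c(\mathcal N_1)$, the function $a\circ\Phi^{-t}\circ Z_t$ has the same integral as $a$, and it is supported in $\mathcal O$ when $-t$ is large. Hence $\int a\circ\Omega=\int a$.

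Let $\mathsf M$ be the Hardy–Littlewood maximal operator, and put $\mathsf m=(\mathsf M|\nabla^2h|^{13/4})^{4/13}$. Then $\|\mathsf m(t)\|_{L^{7/2}}\le C_f\langle t\rangle^{-15/7}$. Since $Z_t$ preserves measure, for almost every $z\in\mathcal O$ we have $\Lambda_-(z)\ne0$ and
$$
\int_{-\infty}^0\langle t\rangle\,\kappa(t)\,dt<\infty,\qquad \kappa(t):=\mathsf m(t,Y_t(z))+\langle t\rangle^{-7/3}.
$$

Fix such a $z$, and let $z'$ be any point with $\Omega(z')=\Omega(z)$. By (13), the two trajectories approach each other and the same torus as $t\to-\infty$. Let $\delta J$ and $\delta\theta$ be their differences in the coordinates of Section 3.1. Inequality (A) of the Appendix involves the maximal function at only one of the two points. It gives
$$
|\delta\dot J|\le C_z\kappa\,(|\delta J|+|\delta\theta|),\qquad |\delta\dot\theta|\le C_z|\delta J|+C_z\kappa\,(|\delta J|+|\delta\theta|).
$$
Let $S(t)=\sup_{t'\le t}(|\delta J|+|\delta\theta|)$. Integrating from $-\infty$, we get
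$$
S(t)\le C_zS(t)\int_{-\infty}^t\langle t'\rangle\,\kappa\,dt'.
$$
So $S(t)=0$ for $-t$ large, and $z'=z$. $\square$

**Proposition 2.** *Let $z_0,z_1\in\mathcal O$. Assume that $\Omega(z_0)$ and $\Omega(z_1)$ lie on the same nonresonant torus, and that $z_1$ is the only preimage of $\Omega(z_1)$. Then $\Lambda_+(z_0)=\Lambda_+(z_1)$.*

*Proof.* Choose $\vartheta\in C_c^\infty((e_*,e_0))$ with $\vartheta(e)=e$ on $I$. For $t>1$, cut off and mollify the potential on the time interval $[-t,t]$. Since characteristics are unique, the regularized flows converge uniformly on compact sets. We thus obtain smooth symplectic diffeomorphisms $\tilde Z_\pm$ of $\mathbb R^6$ such that
$$
|\tilde Z_\pm-Z_{\pm t}|\le t^{-2}\ \text{ on }\mathcal V,\qquad \tilde Z_\pm^{-1}(\mathcal U)\subset\mathcal V .
$$

The Hamiltonians $\mathsf H_\pm=\vartheta\circ e\circ\tilde Z_\pm$ are smooth and supported in $\mathcal V$. As $t\to\infty$ they converge uniformly to $\vartheta(K_\pm)$. These two limits coincide by Lemma 7, since $F$ is strictly decreasing below $e_0$.

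Fix $s\in\mathbb R$, and let $\mathsf A_\pm$ be the time-$s$ maps of $\mathsf H_\pm$. The map $\mathsf A_+^{-1}\mathsf A_-$ is generated in unit time by a Hamiltonian of oscillation at most $2|s|\,\|\mathsf H_+-\mathsf H_-\|_{L^\infty}$, which tends to zero. By Theorem B, it cannot displace a fixed small ball around $z_0$ when $t$ is large.

So this ball contains points $z',z''$ with $\mathsf A_-z'=\mathsf A_+z''=:z$. Since $\tilde Z_\pm$ are symplectic, this means
$$
\tilde Z_-z=\Phi^s\tilde Z_-z',\qquad \tilde Z_+z=\Phi^s\tilde Z_+z'' .
$$
The first identity keeps $z$ in a compact subset of $\mathcal O$. Applying $\Phi^t$ to it and using Lemma 3(ii), we get $\Omega(z)-\Phi^s\Omega(z')\to0$. The second identity gives $\Lambda_+(z)-\Lambda_+(z'')\to0$.

Let $t\to\infty$ and then shrink the ball. By compactness we find $z^s\in\mathcal O$ with
$$
\Omega(z^s)=\Phi^s\Omega(z_0),\qquad \Lambda_+(z^s)=\Lambda_+(z_0).
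$$
Finally choose $s_i$ such that $\Phi^{s_i}\Omega(z_0)\to\Omega(z_1)$. Since $\Omega$ is proper and $z_1$ is the only preimage, $z^{s_i}\to z_1$. The continuity of $\Lambda_+$ concludes the proof. $\square$

## 7. Proofs of Theorems 1 and 2

If either theorem failed, there would be a sequence of counterexamples with $C\to\infty$ and with $\delta\to0$ or $L_0\to\infty$. For Theorem 2 this sequence satisfies (4). For Theorem 1 we check (4) in Section 7.2.

Lemmas 1 and 5 give the existence of the limits and the bound $0\le\Delta E_j\le CL^{-6}$. Up to an interaction term which vanishes as $t\to\pm\infty$,
$$
H(f)=\sum_j\Big(\tfrac12m_j|v_j|^2+H(g_j)\Big).
$$
This gives (2). It remains to reach a contradiction when $M=M_j\not\equiv0$ and $\Delta E_j=0$ along a subsequence.

We shall use an elementary computation. Given a direct orthonormal frame $(\mathbf e_1,\mathbf e_2,\mathbf e_3)$ and a symmetric matrix $A$, put $\mu_A=A_{11}-A_{22}-2iA_{12}$. For $n=\cos\alpha\,\mathbf e_1+\sin\alpha\,\mathbf e_2$,
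$$
n\cdot An=\tfrac12(A_{11}+A_{22})+\tfrac12\operatorname{Re}(\mu_Ae^{2i\alpha}),\qquad \mathbf e_3\cdot(n\wedge An)=-\tfrac12\operatorname{Im}(\mu_Ae^{2i\alpha}). \tag{14}
$$
If $A$ is traceless and nonzero, then $\mu_A\ne0$ in a suitable frame.

### 7.1. Proof of Theorem 2

Here $\nu\to0$.

*Step 1: choice of the stars.* For $p\in\mathbb R^3$ and a unit vector $n$, define the continuous function
$$
\Gamma(p,n)=\int_{\mathbb R}(\mathcal R_{\tau p}n)\wedge M(\tau)\,\mathcal R_{\tau p}n\,d\tau .
$$
Choose a frame in which $\mu_{M(\tau)}\not\equiv0$. Then choose $\varpi\neq0$ with $\int\mu_{M(\tau)}e^{2i\varpi\tau}d\tau\ne0$, and set $p_0=\varpi\mathbf e_3$. By (14), $\Gamma(p_0,\cdot)$ is not constant on the unit circle of $p_0^\perp$.

Hence there are two closed spherical caps $\mathcal C_1,\mathcal C_2$ centered on this circle, and $c_0>0$, such that
$$
|\Gamma(p,n_1)-\Gamma(p,n_2)|\ge c_0\qquad\text{for }n_1\in\mathcal C_1,\ n_2\in\mathcal C_2,\ p\text{ near }p_0. \tag{15}
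$$

Let $\gamma_0>0$ be small, to be fixed in Step 4. By Lemma 4 there is $e^\sharp$ with $0<|\gamma(e^\sharp)|<\gamma_0$. Take a small compact interval $I_0$ around $e^\sharp$ and a small closed ball $B_0\not\ni0$ around $p_0/b(e^\sharp)$. We can arrange that, for all $e\in I_0$ and $\ell\in B_0$:

- $0<|\gamma(e)|\le\gamma_0$;
- (15) holds for $p=b(e)\ell$;
- each cap contains a fraction at least $c_1>0$ of the unit circle of $\ell^\perp$.

Choose $I_1\supset I_0$ and $I$ as in Section 6, and set
$$
\mathcal S=\{e\in I_0,\ \Lambda\in\nu B_0\},\qquad \mathcal Z=\Omega^{-1}(\mathcal S).
$$
By (5) and Lemma 8, $|\mathcal Z|=|\mathcal S|\ge c\nu^2$.

*Step 2: the remainder is negligible for most stars.* Fix a large constant $C_0$, and define
$$
\mathcal E(z)=\frac\nu\varepsilon\int_{\mathbb R}\langle\tau\rangle\,|\nabla r(t,Y_t(z))|\,\mathbf 1_{\{|\Lambda(Z_t(z))|\le C_0\nu\}}\,dt .
$$
For fixed $y$, the bounded velocities with $|y\wedge w|\le C_0\nu$ fill a volume $O(\nu^2|y|^{-2})$. Moreover $|y|^{-2}\in L^{4/3}(B_R)$. Since $Z_t$ preserves measure, Proposition 1 gives
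$$
\frac1{|\mathcal Z|}\int_{\mathcal Z}\mathcal E\,dz\le\frac C\varepsilon\int\langle\tau\rangle\,\|\nabla r\|_{L^4(B_R)}\,d\tau\to0 .
$$
So there are compact sets $\mathcal A\subset\mathcal Z$ with $|\mathcal A|/|\mathcal Z|\to1$ and $\sup_{\mathcal A}\mathcal E\to0$. By Lemma 8, we may also assume that each point of $\mathcal A$ is the only preimage of its image.

Let $z\in\mathcal A$. Recall that $|\nabla\psi_{M(\tau)}|\le C\langle\tau\rangle^{-3}$ on $B_R$. As long as $|\Lambda(Z_t)|\le C_0\nu$, we therefore have
$$
|\Lambda(Z_t)-\Lambda_-|\le(C+o(1))\,\varepsilon/\nu\le C'\nu,
$$
with $C'$ independent of $C_0$. For $C_0$ large, the indicator in $\mathcal E$ is thus always equal to one. In particular,
$$
\int_{-\infty}^t\langle\tau'\rangle\,|\nabla\psi(t',Y_{t'})|\,dt'\le\frac\varepsilon\nu\Big(C\int_{-\infty}^\tau\langle\tau'\rangle^{-2}d\tau'+o(1)\Big). \tag{16}
$$

*Step 3: the limit dynamics.* For $z\in\mathcal N$, let $\mathsf n(z)$ be the direction $\hat y$ at the last apocenter of the unperturbed orbit through $z$. Take any sequence of points $z\in\mathcal A$, and extract a subsequence such that
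$$
K_-(z)\to\bar e,\qquad \Lambda_-(z)/\nu\to\ell,\qquad \mathsf n(\Omega z)\to n_* .
$$
Write $T,b,\gamma$ for their values at $\bar e$. We claim that along a further subsequence
$$
\frac\nu\varepsilon\big(\Lambda_+(z)-\Lambda_-(z)\big)\to-2\gamma\,\big(\Gamma(b\ell,n_*)+O(\gamma)\big). \tag{17}
$$
The constant in $O(\gamma)$ depends only on $M$, $G$ and $\sup b$.

Since $\|\nabla\psi\|_{L^\infty}\to0$, the true trajectory crosses $\Sigma$ transversally, at successive times $t_i$, $i\in\mathbb Z$. Put
$$
n_i=(-1)^i\hat Y_{t_i},\qquad \sigma_i=\frac\nu\varepsilon\big(\Lambda(Z_{t_i})-\Lambda_-\big),\qquad s_i=\int_{t_i}^{t_{i+1}}|\nabla\psi(t,Y_t)|\,dt .
$$
By (16), $\sum_is_i=O(\nu)$. On $[t_i,t_{i+1}]$ the trajectory stays within $Cs_i$ of the unperturbed one with the same initial point. Hence it stays within $o(1)$ of the radial orbit with energy $\bar e$ and axis $n_i$.

The torque is $-2\varepsilon u(|y|)\,\hat y\wedge M\hat y-y\wedge\nabla r$, and its first term is continuous in $y$. With Lemma 3(i), we obtain, uniformly in $i$,
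$$
\begin{aligned}
t_{i+1}-t_i&=T+o(1),\\
n_{i+1}-n_i&=\nu T\big(b\,(\ell+G\sigma_i)\wedge n_i+o(1)\big)+O(s_i),\\
\sigma_{i+1}-\sigma_i&=-2\nu T\big(\gamma\,n_i\wedge M(\nu t_i)n_i+o(1)\langle\nu t_i\rangle^{-3}\big)+s_i',
\end{aligned}
$$
where $\sum_i|s_i'|\le C\mathcal E(z)\to0$.

This is an Euler scheme whose total error vanishes on bounded intervals of $\tau$. Along a subsequence it converges locally uniformly to a solution of
$$
n'=b\,(\ell+G\sigma)\wedge n,\qquad \sigma'=-2\gamma\,n\wedge Mn. \tag{18}
$$
The tails in the third line of the scheme are uniformly summable, up to $o(1)$. So $\sigma(-\infty)=0$, and the left side of (17) converges to $\sigma(+\infty)$.

By Lemma 3(i), the axis of the unperturbed orbit $\Phi^t\Omega(z)$ converges to $\tilde n(\tau)=\mathcal R_{b\tau\ell}\,n_*$. For fixed $\tau<0$, (13) and (16) give
$$
|Z_t(z)-\Phi^t\Omega(z)|\le C\langle\tau\rangle^{-1}+o(1).
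$$
A point on a radial orbit with energy in $I$ determines the axis continuously, up to sign. System (18) is invariant under $n\mapsto-n$. We may therefore assume that $n-\tilde n\to0$ as $\tau\to-\infty$.

Now (18) gives
$$
|\sigma(\tau)|\le2|\gamma|\int_{-\infty}^\tau|M|\,d\tau',\qquad \frac d{d\tau}|n-\tilde n|\le bG|\sigma| .
$$
Hence $|n-\tilde n|\le C|\gamma|\langle\tau\rangle$. Inserting this in the equation for $\sigma$, and using $\int\langle\tau\rangle|M|\,d\tau<\infty$, proves (17).

*Step 4: conclusion.* By rotation invariance, on each torus of $\mathcal S$ the direction $\mathsf n$ is uniformly distributed on the unit circle of $\Lambda^\perp$. Also $|\Omega(\mathcal A)|/|\mathcal S|\to1$. So, far enough along the sequence, there is a nonresonant torus of which $\Omega(\mathcal A)$ covers a fraction greater than $1-c_1$.

This torus contains $\Omega(z_1)$ and $\Omega(z_2)$ for two points $z_1,z_2\in\mathcal A$ with $\mathsf n(\Omega z_1)\in\mathcal C_1$ and $\mathsf n(\Omega z_2)\in\mathcal C_2$. The two points have the same $K_-$ and $\Lambda_-$. By Proposition 2, they also have the same $\Lambda_+$.

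Apply (17) to both sequences and divide by $\gamma\ne0$. With (15) we get $c_0\le C\gamma_0$, where neither $c_0$ nor $C$ depends on $\gamma_0$. For $\gamma_0$ small this is a contradiction. $\square$

### 7.2. Proof of Theorem 1

We work in the frame of the center of mass and set $\nu=|v_1(0)-v_2(0)|/L$. Then
$$
\frac\varepsilon{\nu^2}\le\frac{2\pi}{(1+\eta)(m_1+m_2)} .
$$
Along a subsequence the limits in (4) exist. The limiting relative orbit has unit angular momentum and energy $\frac12-G(m_1+m_2)/(4\pi)>0$. It is therefore hyperbolic and planar. In the normal direction $M(\tau)$ is positive, so $\bar M:=\int M\,d\tau\ne0$.

If $\nu\to0$ along a subsequence, Section 7.1 applies. Otherwise $\nu\ge\nu_0>0$. Multiply (12) by $\tau/(\varepsilon\nu)$, integrate, and use Lemma 6 with $\zeta=1$ and with $\zeta=\tau$. This gives a constant $C$, independent of $a$, such that
$$
|\langle k_{\bar M},a\rangle|\le C\|Da\|\qquad\text{for all }a\in C_c^\infty(\mathcal U). \tag{19}
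$$
By linearity, we may use complex valued $a$.

Choose a frame with $\mu_{\bar M}\ne0$, an energy $e^\sharp$ with $\gamma(e^\sharp)\neq0$, and an interval $I$ around $e^\sharp$. For $\hat\Lambda=\Lambda/|\Lambda|$ near $\mathbf e_3$, extend $(\mathbf e_1,\mathbf e_2)$ smoothly to a frame of $\Lambda^\perp$. If $z=\Phi^sz_0$, where $z_0\in\Sigma$ has polar angle $\alpha$ in this frame, put
$$
\Theta(z)=\exp\big(2i(\alpha+s|\beta|/T)\big).
$$
By Lemma 3(i), $\Theta$ is well defined and smooth for small $\Lambda\neq0$, and $|D\Theta|=2|\beta|/T\le C|\Lambda|$.

The function $\Theta$ has zero average on each torus. So the average of $k_{\bar M}\Theta$ equals that of $\psi_{\bar M}\Theta$. By (14), as $(e,\hat\Lambda,|\Lambda|)\to(e^\sharp,\mathbf e_3,0)$ this average tends to $\gamma(e^\sharp)\,\overline{\mu_{\bar M}}/4\ne0$.

Take
$$
a=\zeta_1(e,\hat\Lambda)\,\zeta_2(|\Lambda|)\,|\Lambda|^{-2}\,\Theta .
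$$
Here $\zeta_1\ge0$ is a fixed bump function with small support near $(e^\sharp,\mathbf e_3)$. The cutoff $\zeta_2$ takes values in $[0,1]$, equals $1$ on $[2\lambda,\lambda_1]$, and vanishes outside $[\lambda,2\lambda_1]$, with $\lambda_1$ small and fixed. By (5), as $\lambda\to0$,
$$
|\langle k_{\bar M},a\rangle|\ge c\log(1/\lambda),\qquad \|Da\|^2\le C\log(1/\lambda).
$$
This contradicts (19). $\square$

## Appendix. Facts on stability and on symplectic maps

**Theorem A** ([10], Sections 2 and 3). *Let $Q$ be a galaxy.*

*(a) There are $c,\delta_0>0$ with the following property. Let $g$ be equimeasurable with $Q$, with finite kinetic energy, and let $\|\phi_g-\phi_Q\|_{L^\infty}+\|\nabla\phi_g-\nabla\phi_Q\|_{L^2}<\delta_0$. Then for some $y_0\in\mathbb R^3$,*
$$
H(g)-H(Q)\ge c\,\|\nabla\phi_g-\nabla\phi_Q(\cdot-y_0)\|_{L^2}^2 .
$$

*(b) Let $\Pi_e$ be the orthogonal projection of $\mathcal H$ onto functions of $e$. For $h\in\dot H^1(\mathbb R^3)$ we have $\|h-\Pi_eh\|\le\|\nabla h\|_{L^2}$. Equality holds only if $h=y_0\cdot\nabla\phi_Q$ for some $y_0\in\mathbb R^3$.*

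**Theorem B** (energy–capacity inequality, [7, 8]). *Let $\mathsf H$ be a smooth, compactly supported Hamiltonian on $[0,1]\times\mathbb R^6$. If its time-one map sends a ball of radius $r$ to a set disjoint from that ball, then*
$$
\int_0^1\big(\max\mathsf H(s,\cdot)-\min\mathsf H(s,\cdot)\big)\,ds\ge\pi r^2 .
$$

Finally, let $p>3$ and let $U\in W^{1,p}_{\rm loc}(\mathbb R^3)$ be continuous. Morrey's inequality on the ball of center $y$ and radius $|y-y'|$ gives, for all $y$ and $y'$,
$$
|U(y)-U(y')|\le C_p\,|y-y'|\,\big(\mathsf M|\nabla U|^p\big)^{1/p}(y). \tag{A}
$$

## References

1. J. Binney, S. Tremaine, *Galactic Dynamics*, 2nd ed., Princeton University Press, 2008.
2. E. Brué, M. Colombo, C. De Lellis, Positive solutions of transport equations and classical nonuniqueness of characteristic curves, *Arch. Ration. Mech. Anal.* 240 (2021).
3. J. Campos, M. del Pino, J. Dolbeault, Relative equilibria in continuous stellar dynamics, *Comm. Math. Phys.* 300 (2010).
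4. L. Caravenna, G. Crippa, A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation, *Comm. Partial Differential Equations* 46 (2021).
5. F. Cardin, C. Viterbo, Commuting Hamiltonians and Hamilton–Jacobi multi-time equations, *Duke Math. J.* 144 (2008).
6. Y. Guo, G. Rein, Isotropic steady states in galactic dynamics, *Comm. Math. Phys.* 219 (2001).
7. H. Hofer, Estimates for the energy of a symplectic map, *Comment. Math. Helv.* 68 (1993).
8. H. Hofer, E. Zehnder, *Symplectic Invariants and Hamiltonian Dynamics*, Birkhäuser, 1994.
9. J. Krieger, Y. Martel, P. Raphaël, Two-soliton solutions to the three-dimensional gravitational Hartree equation, *Comm. Pure Appl. Math.* 62 (2009).
10. M. Lemou, F. Méhats, P. Raphaël, Orbital stability of spherical galactic models, *Invent. Math.* 187 (2012).
11. D. Lynden-Bell, On a mechanism that structures galaxies, *Mon. Not. R. Astron. Soc.* 187 (1979).
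12. Y. Martel, F. Merle, Inelastic interaction of nearly equal solitons for the quartic gKdV equation, *Invent. Math.* 183 (2011).
13. Y. Martel, F. Merle, Inelasticity of soliton collisions for the 5D energy critical wave equation, *Invent. Math.* 214 (2018).
14. Y.-G. Oh, S. Müller, The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology, *J. Symplectic Geom.* 5 (2007).
15. L. Spitzer, Disruption of galactic clusters, *Astrophys. J.* 127 (1958).
16. M. D. Weinberg, Adiabatic invariants in stellar dynamics. I. Basic concepts, *Astron. J.* 108 (1994).
17. Y. Wu, Existence of multisoliton solutions of the gravitational Hartree equation in three dimensions, *Trans. Amer. Math. Soc.*
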